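\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\I}{\mathbb I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\per}{{\rm P}}
\newcommand{\free}{{\rm F}}
\newcommand{\fin}{{\rm fin}}
\newcommand{\eps}{\varepsilon}

\title{The two-point function plateau at every coupling for hierarchical\\
spin models and self-avoiding walk in dimensions 4 and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the critical finite-size scaling of the two-point function of the hierarchical $n$-component $|\varphi|^4$ model in dimensions $d\ge4$, with free or periodic boundary conditions, for every coupling $g\in(0,\infty]$, every block side $L\ge2$ and every $n\ge0$. This includes the hierarchical Ising, XY and Heisenberg models, and the weakly and strictly self-avoiding walks. In each case the decay $|x|^{-(d-2)}$ ends in a plateau whose height follows a universal profile across the critical window, with exact logarithmic corrections when $d=4$. Park and Slade proved this for small $g$, large $L$ and $n\ge1$. The main new tool is an inequality which shows that the renormalised coupling constant decreases along the entire renormalisation group flow.
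\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

In dimensions $d\ge4$, the critical two-point function of a spin system in a finite volume $V$ is expected to decay as $|x|^{-(d-2)}$ only until it meets a constant of order $V^{-1/2}$, with a logarithmic correction if $d=4$. This constant is the \emph{plateau}. Park and Slade \cite{PS} established it for the hierarchical $|\varphi|^4$ model, together with its profile in the critical window and its dependence on the boundary condition. Their proof builds on \cite{BBS,MPS}. It needs the block side $L$ to be large and the coupling $g$ to be small depending on $L$. It is conjectured in \cite{MPS} that the theorem there on the critical point and susceptibility needs neither hypothesis, and \cite[Problem~2]{PS} asks for the plateau for self-avoiding walk.

Related results are as follows. On the Euclidean torus, Park \cite{Park} obtained the plateau at the critical point for small $g$, and plateau bounds for the Ising model in $d>4$ are proved in \cite{LPS}. The infinite-volume two-point function of the $4$-dimensional hierarchical weakly self-avoiding walk was analysed at small coupling in \cite{BI}. At strong coupling, Gaussianity of the scaling limits of the Ising and $\varphi^4$ models on $\mathbb Z^4$ is proved in \cite{AD}. For Dyson's hierarchical model in $d=4$, convergence to the Gaussian fixed point was proved with computer assistance for Ising spins by Hara, Hattori and Watanabe \cite{HHW}, and for $O(n)$ spins with $n$ sufficiently large by Watanabe \cite{Wat}.

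We remove all small parameters from the hierarchical theory. For $d\ge4$ we prove:
\begin{itemize}
\item The plateau theorem of \cite{PS} holds for all $g>0$ and $L\ge2$, and also for the $n$-vector models ($g=\infty$).
\item It holds for $n=0$, for both weakly and strictly self-avoiding walk. This solves the hierarchical part of \cite[Problem~2]{PS}.
\item The asymptotic formula remains valid through the crossover from the critical window to the Gaussian regime.
\item The critical block spin converges to the Gaussian fixed point for every $n\ge1$. The proof is by hand, and it covers the models of \cite{HHW,Wat}.
\end{itemize}

We work with Laplace transforms of block spins and use the Lee--Yang property to control their Taylor coefficients. This framework comes from \cite{New,Koz,KW,HHW,Wat}. To it we add a differential inequality, Proposition~\ref{prop:key}, which resembles the gradient estimate of Li and Yau \cite{LY}. For $n=1$ it implies $u_2u_6\ge4u_4^2$ for the cumulants $u_k$ of a block spin. Its proof uses the parabolic maximum principle; see \cite{ABBD} for another correlation inequality obtained from that principle.

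\medskip\noindent
Notation: $a\sim b$ means $a/b\to1$, and $a\asymp b$ means that $a/b$ is bounded above and below by positive constants. Constants may depend on $d,L,n,g$.

\subsection{The model}

\subsubsection{The hierarchical Laplacian}

Fix integers $d\ge4$ and $L\ge2$, and set $m=L^d$ and $\ell=L^2$. The box $\Lambda_N=\{0,\dots,L^N-1\}^d$ is partitioned into \emph{$j$-blocks}, which are translates of $\Lambda_j$. Let $j_{xy}$ be the least $j$ for which $x$ and $y$ share a $j$-block, let $o$ be the origin, and let $Q_j(x,y)=m^{-j}\mathbf 1_{j_{xy}\le j}$. The Laplacians of \cite{PS}, with periodic ($*=\per$) or free ($*=\free$) boundary conditions, are
\begin{equation}\label{eq:J}
-\Delta_N^*=1-J,\qquad J=\sum_{j=1}^N(\ell-1)\ell^{-j}Q_j+\tau\ell^{-N}Q_N,
\qquad \tau=\begin{cases}1&(*=\per)\\1-q&(*=\free),\end{cases}
\end{equation}
where $q=(1-L^{-d})/(1-L^{-d-2})\in(0,1)$. Let $\C^*_{a,N}(x)=(-\Delta_N^*+a)^{-1}(o,x)$, and let $\C_{0,\infty}$ be the massless Green function in infinite volume. For $x\ne o$,
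\begin{equation}\label{eq:C0}
\C_{0,\infty}(x)=\sum_{i\ge j_{ox}}m^{-i}(\ell^i-\ell^{i-1})\asymp|x|^{-(d-2)}.
\end{equation}

\subsubsection{Spins and walks}

Let $\nu\in\R$, $g\in(0,\infty]$ and $\theta=n/2$. For $n\ge1$ and $g<\infty$, the field $\varphi:\Lambda_N\to\R^n$ has density proportional to
\[
\exp\Big[-\tfrac12(\varphi,-\Delta^*_N\varphi)-\sum_x\big(\tfrac14g|\varphi_x|^4+\tfrac12\nu|\varphi_x|^2\big)\Big].
\]
For $g=\infty$ we drop the sum over $x$ and use instead the uniform measure on $|\varphi_x|^2=ne^{-\nu}$. This is the $n$-vector model, with the inverse temperature absorbed in the spins. The two-point function is $G^*_{\nu,N}(x)=\frac1n\langle\varphi_o\cdot\varphi_x\rangle$.

For $g<\infty$ and any $n\ge0$, put
\begin{equation}\label{eq:ak}
a_k=\frac1{\Gamma(\theta+k)}\int_0^\infty T^{\theta+k-1}e^{-gT^2-(\nu+1)T}\,dT,
\end{equation}
with $a_0=1$ if $n=0$. For $n=0$ and $g=\infty$, put $a_0=1$, $a_1=e^{-\nu}$ and $a_k=0$ for $k\ge2$. For $n=0$ we define
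\begin{equation}\label{eq:walk}
G^*_{\nu,N}(x)=\sum_{\omega:o\to x}\ \prod_iJ(\omega_{i-1},\omega_i)\prod_ya_{k_y},
\end{equation}
where $\omega$ is any finite sequence in $\Lambda_N$ from $o$ to $x$, and $k_y$ counts its visits to $y$. For $g=\infty$ this is the strictly self-avoiding walk. For $g<\infty$, integration over holding times shows that \eqref{eq:walk} equals $\int_0^\infty\E_o[e^{-g\sum_yL_{T,y}^2-\nu T}\mathbf 1_{X(T)=x}]\,dT$, where $X$ has generator $\Delta_N^*$ and local times $L_{T,y}$. This is the continuous-time weakly self-avoiding walk.

In all cases the susceptibility is $\chi_N^*(\nu)=\sum_xG^*_{\nu,N}(x)$.

\subsection{Main results}

Throughout, $d\ge4$, $L\ge2$ and $n\ge0$ are arbitrary integers and $g\in(0,\infty]$ is arbitrary. Let $\hat\gamma=\frac{n+2}{n+8}$ and $B=(n+8)(1-L^{-4})$.

\begin{theorem}\label{thm:chi}
There are $\nu_c\in\R$ and $A_d>0$ such that $\chi_\infty(\nu)=\lim_N\chi_N^*(\nu)$ exists, is independent of $*$, and is finite exactly when $\nu>\nu_c$. As $\eps\downarrow0$,
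\[
\chi_\infty(\nu_c+\eps)\sim A_d\,\eps^{-1}\times\begin{cases}(\log\eps^{-1})^{\hat\gamma}&(d=4)\\1&(d>4).\end{cases}
\]
\end{theorem}

With a constant $g_\infty>0$ constructed in Section~\ref{sec:near}, define
\[
b_N=\begin{cases}(BN)^{-1}&(d=4)\\g_\infty L^{-(d-4)N}&(d>4),\end{cases}
\qquad
v_N=A_dL^{-2N}\times\begin{cases}(N\log L^2)^{\hat\gamma}&(d=4)\\1&(d>4).\end{cases}
\]
The window scale and the large-field scale are
\[
w_N=b_N^{1/2}v_N,\qquad h_N=b_N^{-1/4}L^{-(d-2)N/2},
\]
as in \cite{PS}. The universal profile is
\[
f_n(s)=\frac{\int_{\R^n}|x|^2e^{-\frac14|x|^4-\frac s2|x|^2}dx}{n\int_{\R^n}e^{-\frac14|x|^4-\frac s2|x|^2}dx}\quad(n\ge1),
\qquad f_0(s)=\int_0^\infty xe^{-\frac14x^4-\frac s2x^2}dx.
\]
The effective critical points are $\nu_{c,N}^\per=\nu_c$ and a point $\nu_{c,N}^\free$, defined in Section~\ref{sec:pfmain}, which satisfies
\begin{equation}\label{eq:shift}
\nu_c-\nu_{c,N}^\free\sim qv_N.
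\end{equation}

\subsubsection{The plateau}

\begin{theorem}\label{thm:plateau}
There is a strictly positive function $G_c$, with $G_c(x)\sim\C_{0,\infty}(x)$ as $|x|\to\infty$, for which the following holds. Let $*\in\{\per,\free\}$, let $s_N$ be bounded below with $s_Nw_N/v_N\to0$, and let $\nu=\nu^*_{c,N}+s_Nw_N$. As $N\to\infty$, uniformly in $x\in\Lambda_N$,
\[
G^*_{\nu,N}(x)\sim G_c(x)+f_n(s_N)h_N^2.
\]
Moreover, $\chi_N^*(\nu)\sim L^{dN}f_n(s_N)h_N^2$.
\end{theorem}

The case of constant $s_N$, small $g$, large $L$ and $n\ge1$ is the main theorem of \cite{PS}. Since $w_N=o(v_N)$, the windows for the two boundary conditions are disjoint.

\subsubsection{The Gaussian regime and the block spin}

\begin{theorem}\label{thm:gauss}
Let $s_N\to s>0$ and $\nu=\nu^*_{c,N}+s_Nv_N$. Let $a=s$ for $*=\per$ and $a=s-q$ for $*=\free$. As $N\to\infty$, uniformly in $x\in\Lambda_N$,
\[
G^*_{\nu,N}(x)\sim\C^*_{aL^{-2N},N}(x)+G_c(x)-\C_{0,\infty}(x)\asymp(|x|\vee1)^{-(d-2)}.
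\]
Moreover, $\chi^*_N(\nu)\sim s^{-1}L^{2N}$.
\end{theorem}

By \eqref{eq:shift}, the point $\nu_c$ lies in this regime for free boundary conditions, so they produce no plateau there.

\begin{theorem}\label{thm:triv}
Let $n\ge1$ and $\nu=\nu_c$. On $\Lambda_N$, with the last term of $J$ in \eqref{eq:J} omitted, the block spin $L^{-(d+2)N/2}\sum_x\varphi_x$ converges in law to a standard Gaussian vector.
\end{theorem}

The proofs use only that $m\ge2$ is an integer and $1<\ell\le\sqrt m$. Thus Theorem~\ref{thm:triv} also holds for Dyson's model with $m=2$ and $\ell=\sqrt2$, which is the setting of \cite{HHW,Wat}.

\subsection{Open problems}

Our method depends on the hierarchical structure, and we prove nothing about the Euclidean parts of Problems~1 and~2 of \cite{PS}. Also, we define $\nu_{c,N}^\free$ by an exact equation but evaluate it only to the order \eqref{eq:shift}. A finer expansion is given at weak coupling in \cite{MPS,PS}, and we do not extend it.

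\subsection{Guide to paper}

Section~\ref{sec:red} reduces the main results to Theorems~\ref{thm:bulk} and~\ref{thm:obs}. Section~\ref{sec:key} proves that the coupling constant is monotone. Theorem~\ref{thm:bulk} is proved in Section~\ref{sec:flow} and Theorem~\ref{thm:obs} in Section~\ref{sec:obs}. The appendix proves two lemmas on entire functions.

\section{Reduction of proof of main results}\label{sec:red}

\subsection{Generating functions}

Let $\cE$ be the space of entire functions $F(z)=\sum_ka_kz^k/k!$ of exponential type zero, with the norms $\sum_k|a_k|t^k$ for $t>0$. In $\cE$, a bounded sequence converges if its coefficients do. Let $D=z\partial_z^2+\theta\partial_z$. Multiplication and $e^{tD}$ are continuous on $\cE$, and the coefficients of $e^{tD}F$ are
\begin{equation}\label{eq:heat}
a_k(t)=\sum_{l\ge0}\frac{t^l}{l!}(\theta+k)_l\,a_{k+l}=\E\,F^{(k)}(t\Gamma_{\theta+k}).
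\end{equation}
Here $(\cdot)_l$ is the rising factorial and $\Gamma_\alpha$ is a Gamma variable of shape $\alpha$, with $\Gamma_0=0$.

For $n\ge1$, let $\Omega(|h|^2/2)$ be the Laplace transform of the uniform probability measure on $\{|\varphi|^2=n\}$. For $n=0$, let $\Omega(z)=1+z$. In both cases $D\Omega=\theta\Omega$ and $\Omega(0)=\Omega'(0)=1$. Let $F_0$ have the coefficients \eqref{eq:ak} if $g<\infty$, and let $F_0(z)=\Omega(e^{-\nu}z)$ if $g=\infty$.

\emph{Step $j$} of the renormalisation group (RG) flow consists of the \emph{reblocking}
\[
F_{j-1}(z)\mapsto F_{j-1}\big(z/(m\ell)\big)^m,
\]
followed by evolution under $e^{tD}$ for $0\le t\le\ell-1$. Its result is $F_j$. In volume $\Lambda_N$ we finish with $F_\fin=e^{\tau D}F_N$.

The function $F$ at time $t$ of step $j$ describes the block $\Lambda_j$ with couplings $\sum_{1\le i<j}(\ell-1)\ell^{-i}Q_i+t\ell^{-j}Q_j$, in the following sense.
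\begin{itemize}
\item For $n\ge1$, $F(|h|^2/2)$ is proportional to the Laplace transform of $\phi=(m\ell)^{-j/2}\sum_{x\in\Lambda_j}\varphi_x$. Indeed $D$ acts as $\frac12\Delta_h$, so $e^{tD}$ multiplies the measure by $e^{t|\phi|^2/2}$.
\item For $n=0$, the $k$th coefficient of $F$ is $(m\ell)^{-jk}$ times the total weight of ordered $k$-tuples of walks in $\Lambda_j$, where $k_y$ in \eqref{eq:walk} counts the visits of all $k$ walks. These exponential generating functions multiply over uncoupled blocks. Cutting one of the $k$ walks at a marked step gives $\partial_ta_k=ka_{k+1}$, which is $\partial_tF=DF$.
\end{itemize}

Let $\cL$ be the set of nonconstant functions $F(0)\prod_i(1+\gamma_iz)$ with $F(0)>0$, $\gamma_i>0$ and $\sum_i\gamma_i<\infty$. Let $\cC_0$ be the set of functions obtained from $\Omega$ by finitely many operations
\begin{equation}\label{eq:ops}
F(z)\mapsto cF(az)^k\quad(a,c>0,\ k\ge1\text{ an integer}),\qquad F\mapsto e^{tD}F\quad(t\ge0).
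\end{equation}
Let $\cC$ consist of the nonconstant limits in $\cE$ of elements of $\cC_0$ that are positive at $0$. By continuity, \eqref{eq:ops} preserves $\cC$. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:LY}
We have $\cC\subset\cL$ and $F_0\in\cC$. Hence the whole RG flow lies in $\cC\subset\cL$.
\end{lemma}

For $F\in\cL$ let $p_k=\sum_i\gamma_i^k$, and set
\[
y=\partial_z\log F=\sum_i\frac{\gamma_i}{1+\gamma_iz}=\sum_{k\ge1}p_k(-z)^{k-1},\qquad H=z\partial_zy+\theta y,\qquad E=zy^2.
\]
The last series is used only near $0$. Under $e^{tD}$ we have $\partial_t\log F=H+E$, and so
\begin{equation}\label{eq:pk}
\partial_tp_k=k\sum_{i+l=k+1}p_ip_l-k(k+\theta)p_{k+1}.
\end{equation}
Reblocking multiplies $p_k$ by $m(m\ell)^{-k}$. Our coordinates are
\[
u=\frac1{p_1},\quad \hat g=\frac{p_2}{2p_1^4},\quad\lambda=\frac{p_2}{p_1^2},\quad\kappa_0=(1+\theta)\lambda,\quad R=\frac{p_1p_3}{p_2^2},\quad S=\frac{p_1^2p_4}{p_2^3}.
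\]
We call $\hat g$ the \emph{renormalised coupling constant}. Reblocking multiplies $u$ by $\ell$, $\hat g$ by $L^{4-d}$ and $\lambda$ by $1/m$, and it fixes $R$ and $S$. With $\partial_\rho=p_1^{-1}\partial_t$, \eqref{eq:pk} gives
\begin{align}
\partial_tu&=-1+\kappa_0,\label{eq:u}\\
\partial_\rho\log\hat g&=-2\lambda\big[(2+\theta)R-2(1+\theta)\big],\label{eq:g}\\
\partial_\rho R&=3-R+\lambda\big[4(2+\theta)R^2-(1+\theta)R-3(3+\theta)S\big].\label{eq:R}
\end{align}
We write $u_j,\hat g_j,u_\fin$ for the values at $F_j$ and $F_\fin$, and $\int_j$ for the integral over step $j$. Then
\begin{equation}\label{eq:rec}
u_j-1=\ell(u_{j-1}-1)+\int_j\kappa_0\,dt,\qquad \chi_N^*=\ell^N/u_\fin.
\end{equation}

\subsection{Integration to the final scale}

\begin{theorem}\label{thm:bulk}
(a) Along the flow, $0<\kappa_0\le1$ and $\hat g$ is nonincreasing. Each $u_j$ is strictly increasing in $\nu$. There is $\nu_c\in\R$ such that $\sup_ju_j\le1$ if and only if $\nu\le\nu_c$, and $u_j(\nu_c)\to1$.

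(b) Fix $K\ge2$ and let $\I_N=\{\nu:K^{-1}\le u_N(\nu)\le K\}$. For large $N$ this is a compact interval containing $\nu_c$, and its length tends to $0$. Uniformly in large $N$ and $\nu\in\I_N$, in each step $j\le N$,
\begin{equation}\label{eq:bulk1}
u\asymp1,\qquad R=O(1),\qquad\hat g=O(b_j),\qquad u_j-1=\ell^{j-N}(u_N-1)+O(b_j).
\end{equation}
As $N\to\infty$, uniformly on $\I_N$,
\begin{equation}\label{eq:bulk2}
\hat g_N\sim b_N,\qquad\partial_\nu u_N\sim v_N^{-1}.
\end{equation}
\end{theorem}

Letting $N\to\infty$ in \eqref{eq:bulk1} shows that $u_j(\nu_c)=1+O(b_j)$.

For the last integration, let $\cK_0=1$ and $\cK_\alpha(\sigma)=\Gamma(\alpha)^{-1}\int_0^\infty\zeta^{\alpha-1}e^{-\sigma\zeta-\zeta^2}d\zeta$ for $\alpha>0$. Then $f_n=\cK_{\theta+1}/\cK_\theta$, and $\cK_\alpha(\sigma)\sim\sigma^{-\alpha}$ as $\sigma\to\infty$. The following lemma is also proved in Appendix~\ref{app}.

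\begin{lemma}\label{lem:zero}
Consider a sequence of $F\in\cL$ and $\tau>0$ with $F(0)=1$, $\tau p_1\asymp1$, $\lambda\to0$ and $R=O(1)$. Let $\eps=\tau\sqrt{p_2/2}$, and suppose that $\sigma=(1-\tau p_1)/\eps$ is bounded below. Then, for fixed $\alpha\ge0$ and $k\ge0$,
\[
\E F(\tau\Gamma_\alpha)\sim\eps^{-\alpha}\cK_\alpha(\sigma),\qquad a_k(\tau)\sim p_1^k\eps^{-\theta-k}\cK_{\theta+k}(\sigma).
\]
\end{lemma}

\begin{theorem}\label{thm:obs}
There is a function $G_c>0$, with $G_c(x)\sim\C_{0,\infty}(x)$ as $|x|\to\infty$, with the following property. Let $\nu=\nu_N\in\I_N$, and suppose that $b_N^{-1/2}(u_N-\tau)$ is bounded below. Then $G^*_{\nu,N}(x)\to G_c(x)$ for each fixed $x$. If instead $j=j_{ox}\to\infty$ with $j\le N$, then, with $c_i=\ell^i/u_i$,
\begin{equation}\label{eq:obs}
G^*_{\nu,N}(x)\sim\sum_{i=j}^Nm^{-i}(c_i-c_{i-1})+\frac\tau{u_N}\,\frac{\chi_N^*}{m^N}.
\end{equation}
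\end{theorem}

\subsection{Proof of main results}\label{sec:pfmain}

\begin{proof}[Proof of Theorems~\ref{thm:chi} and~\ref{thm:triv}]
By \eqref{eq:rec}, $\ell^{-j}(u_j-1)$ increases to a finite limit, which is positive exactly when $\nu>\nu_c$. By \eqref{eq:u}, $|u_\fin-u_N|\le1$. So $1/\chi^*_N$ converges to that limit.

Every small $\eps$ can be written as $sv_N$ with $s$ in a fixed compact subset of $(0,\infty)$. At $\nu_c+\eps$, \eqref{eq:bulk2} gives $u_N-1=s+o(1)$. In all later steps $p_1\le1$, so $\kappa_0=O(\hat g_N)$. Hence $\chi_\infty\sim\ell^N/s=\ell^Nv_N/\eps$. Since $N\log L^2\sim\log\eps^{-1}$, Theorem~\ref{thm:chi} follows.

At $\nu_c$, the function $F_N$ has $p_1\to1$ and $p_2\to0$. Thus $F_N(z)/F_N(0)\to e^z$ for $z\ge0$, which is Theorem~\ref{thm:triv}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:plateau} and~\ref{thm:gauss}]
Take $K$ large, and for large $N$ define $\nu_{c,N}^\free$ by
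\[
u_N(\nu_{c,N}^\free)=1-q.
\]
Then \eqref{eq:bulk2} gives \eqref{eq:shift}. In either theorem, write $\nu=\nu^*_{c,N}+s'w_N$. For both boundary conditions, $\nu\in\I_N$ and
\[
u_N-\tau=s'b_N^{1/2}(1+o(1))+O(b_N).
\]
Apply Lemma~\ref{lem:zero} to $F_N/F_N(0)$. Here $\eps=\tau u_N^{-2}\hat g_N^{1/2}$ and $\sigma=(u_N/\tau)\hat g_N^{-1/2}(u_N-\tau)$, so
\[
\frac1{u_\fin}=\frac{a_1(\tau)}{a_0(\tau)}\sim\frac{u_N}\tau\,b_N^{-1/2}f_n(\sigma)\sim b_N^{-1/2}f_n(s').
\]
The last relation holds when $s'$ is bounded, because then $u_N\to\tau$ and $\sigma-s'\to0$. It holds when $s'\to\infty$ because $f_n(\sigma)\sim1/\sigma$. By passing to subsequences it holds in general. This gives both formulas for $\chi_N^*$.

For the two-point function, it suffices to treat sequences $x=x_N$ along which $x$ is constant or $j=j_{ox}\to\infty$. The first case is immediate from Theorem~\ref{thm:obs}. Consider the second.

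In Theorem~\ref{thm:plateau}, $u_N\to\tau$, so the last term of \eqref{eq:obs} is asymptotic to $f_n(s_N)h_N^2$. If $N-j\to\infty$, the sum in \eqref{eq:obs} is asymptotic to \eqref{eq:C0}, by \eqref{eq:bulk1} and dominated convergence. If $N-j$ is bounded, the sum and $G_c(x)$ are both $O((\ell/m)^N)$. This is $o(f_n(s_N)h_N^2)$, since $s_Nb_N^{1/2}\to0$.

In Theorem~\ref{thm:gauss}, $u_N\to\tau+s=1+a$. Let $\bar c_i=\ell^i/(1+a\ell^{i-N})$. Diagonalising $\Delta_N^*$ with the projections $Q_{i-1}-Q_i$ and $Q_N$ gives
\[
\C^*_{a\ell^{-N},N}(x)=\sum_{i=j}^Nm^{-i}(\bar c_i-\bar c_{i-1})+\frac{\ell^N}{m^N}\Big(\frac1s-\frac1{\tau+s}\Big).
\]
Here $\bar c_i-\bar c_{i-1}\asymp\ell^i$, and $c_i=\bar c_i+o(\ell^i)$ uniformly by \eqref{eq:bulk1}. So this expression agrees asymptotically with \eqref{eq:obs} term by term, and it is of order $|x|^{-(d-2)}$. Finally, $G_c(x)-\C_{0,\infty}(x)=o(|x|^{-(d-2)})$.
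\end{proof}

\section{A non-perturbative RG step}\label{sec:key}

\begin{proposition}\label{prop:key}
Every $F\in\cC$ satisfies $\kappa_0\le1$ and
\begin{equation}\label{eq:key}
H+\kappa_0E\ge\theta p_1\qquad(z\ge0).
\end{equation}
\end{proposition}

Expansion at $z=0$ gives
\begin{equation}\label{eq:taylor}
H+\kappa_0E-\theta p_1=\frac{p_2^2}{p_1}\big[(2+\theta)R-2(1+\theta)\big]z^2+\frac{p_2^3}{p_1^2}\big[(1+\theta)(2R+1)-(3+\theta)S\big]z^3+O(z^4).
\end{equation}
With \eqref{eq:g}, the proposition therefore shows that $\hat g$ is nonincreasing under $e^{tD}$. Reblocking does not increase $\hat g$ either, since $d\ge4$.

For $n=0$ the proposition is elementary. We have $p_2\le p_1^2$, and Cauchy--Schwarz gives $y\,\partial_z^2y\ge2(\partial_zy)^2$. So $-\partial_zy/y^2$ is at most its value $\lambda$ at $0$, which is \eqref{eq:key}.

In the rest of the section $n\ge1$. By continuity we may assume that $F\in\cC_0$. We prove the stronger statement that $H$ is a convex function of $E$.

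\subsection{The slope and its evolution}

We first record a monotonicity property:
\begin{equation}\label{eq:mono}
DF/F=H+E\quad\text{is nondecreasing on }[0,\infty).
\end{equation}
Indeed, the numbers $\Gamma(\theta+k)a_k$ are the moments of a positive measure on $[0,\infty)$, so they are log-convex in $k$. Hence the ratio $(\theta+k)a_{k+1}/a_k$ of the coefficients of $DF$ and $F$ is nondecreasing, and Chebyshev's association inequality gives \eqref{eq:mono}. The same argument applies to \eqref{eq:ak} when $n=0$, where the ratio vanishes at $k=0$.

Write $z=r^2/2$. In this section a prime denotes $\partial_r$. Let $M=(\log F)'=ry$. Then $M'>0$, since it is a variance, and
\[
H=\tfrac12\big(M'+(n-1)y\big),\qquad E=\tfrac12M^2.
\]
Define
\[
\kappa=-\frac{H'}{E'},\qquad\delta=-\frac{ry'}y=1-\frac{rM'}M,\qquad\xi=-\frac{rM''}{M'},\qquad\beta=2\kappa rM.
\]
The function $\kappa$ is smooth and even, with $\kappa(0)=\kappa_0$, and $\kappa\le1$ by \eqref{eq:mono}. For $r>0$ we have $0<\delta<1$. Direct differentiation gives
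\begin{equation}\label{eq:ident}
r\delta'=(1-\delta)(\xi-\delta),\qquad\beta=\xi+(n-1)\frac\delta{1-\delta},\qquad r\beta'=(2-\delta)\beta+2r^2M\kappa'.
\end{equation}

Now let $F$ evolve under $e^{tD}$, and let $\mathcal A=\frac12\partial_r^2+(M+\frac{n-1}{2r})\partial_r$. From $\partial_t\log F=H+E$ we get
\[
(\partial_t-\mathcal A)(H+E)=0,\qquad(\partial_t-\mathcal A)E=-\mathcal Q,\qquad\mathcal Q=\tfrac12\big(M'^2+(n-1)y^2\big).
\]
Using $M''=-2\kappa E'-(n-1)y'$, we find
\[
-\frac{\mathcal Q'}{E'}=2\kappa M'+(n-1)\Theta,\qquad\Theta=\frac{\delta^2}{r^2(1-\delta)}.
\]
Differentiate the two evolution equations in $r$ and form the quotient $1-\kappa=(H+E)'/E'$. The result is
\[
\partial_t\kappa=\tfrac12\kappa''+b\kappa'+(1-\kappa)\big(2\kappa M'+(n-1)\Theta\big),\qquad b=M+\frac{n-1}{2r}+\frac{E''}{E'}.
\]
Therefore $\psi=\kappa'$ satisfies
\begin{equation}\label{eq:psi}
\partial_t\psi=\tfrac12\psi''+b\psi'+c\psi+(1-\kappa)\big(2\kappa M''+(n-1)\Theta'\big),
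\end{equation}
with $c=b'+2(1-2\kappa)M'-(n-1)\Theta$. By \eqref{eq:ident},
\[
2r^3\kappa M''=-(1-\delta)\beta\xi,\qquad r^3\Theta'=\frac\delta{1-\delta}\big[(2-\delta)(\xi-\delta)-2\delta\big].
\]
Combining these gives the identity
\begin{equation}\label{eq:source}
r^3\big(2\kappa M''+(n-1)\Theta'\big)=-(1-\delta)\xi^2-(n-1)\frac{\delta^2}{1-\delta}\,\Xi,\qquad\Xi=4-\delta-\frac\xi\delta.
\end{equation}

\subsection{Boundary behaviour and a barrier}

\begin{lemma}\label{lem:bdry}
Let $F\in\cC_0$ evolve under $e^{tD}$ for $0\le t\le T$. Then $c$ is bounded above, and $\psi$ extends continuously to $[0,T]\times[0,\infty]$ with value $0$ at $r=0,\infty$. If $n\ge2$, then $\Xi$ extends continuously with value $1$ at $r=0,\infty$.
\end{lemma}

\begin{proof}
As $r\to0$, we have $\delta\sim r^2p_2/p_1$ and $\xi\sim3r^2p_2/p_1$. Also $b=M+\frac{n+1}{2r}+(\log(yM'))'$, where $yM'$ is smooth, even and positive. This gives the claims at $0$.

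By induction over \eqref{eq:ops},
\[
F=\int_{(S^{n-1})^k}e^{ar\sum_i\sigma_i^{(1)}}\Psi_t(\sigma)\,d\sigma
\]
for some $k$ and $a>0$, with $\Psi_t$ positive and smooth in $(t,\sigma)$. If $n\ge2$, the exponent has a unique maximum, and it is nondegenerate. Laplace's method gives an asymptotic expansion
\[
\log F=kar-\alpha\log r+c_0(t)+c_1(t)r^{-1}+\cdots,\qquad\alpha=k(n-1)/2,
\]
uniformly in $t$. It can be differentiated term by term, because the derivatives of $e^{-kar}F$ are integrals of the same type. Hence $\kappa\to1/k$, $\psi\to0$, $b'\to0$, $M'\to0$, $\delta\to1$ and $\xi\to2$.

If $n=1$, then $F$ is a finite sum of exponentials, and $M'=e^{-2ar}P_t(e^{-2ar})$ with $P_t$ analytic and positive at $0$. So $\kappa=-M''/(2MM')$ converges, while $\psi$, $b'$ and $M'$ tend to $0$. In both cases $\Theta\ge0$, so $c$ is bounded above.
\end{proof}

\begin{lemma}\label{lem:barrier}
Let $n\ge2$ and $F\in\cC_0$. If $\kappa'\le0$ on $(0,\infty)$, then $\Xi>0$ on $[0,\infty]$.
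\end{lemma}

\begin{proof}
By \eqref{eq:ident} and $\kappa'\le0$,
\[
r\xi'\le(2-\delta)\xi+\frac{n-1}{1-\delta}\big(\delta(3-\delta)-\xi\big).
\]
Suppose that $\Xi$ has a first zero in $(0,\infty)$. There $\xi=\delta(4-\delta)$ and $r\delta'=\delta(1-\delta)(3-\delta)$, so
\[
r\big(\delta(4-\delta)-\xi\big)'\ge\frac\delta{1-\delta}\Big[n-1-(1-\delta)(2-\delta)(7\delta-2-2\delta^2)\Big].
\]
Put $w=(1-\delta)(2-\delta)$. Then $7\delta-2-2\delta^2=3-2w-(1-\delta)\le3-\frac52w$, and $w(3-\frac52w)\le\frac9{10}$. As $n-1\ge1$, the derivative of $\delta\Xi$ is strictly positive, which is impossible at a first zero.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}

We show that $\kappa'\le0$ for every $F\in\cC_0$. For $F=\Omega$, the sum $H+E$ is constant, so $\kappa\equiv1$. The first operation in \eqref{eq:ops} rescales $r$ and divides $\kappa$ by $k$, so it preserves the property.

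Consider the evolution $e^{tD}$. The set of times at which $\psi\le0$ everywhere is closed. Let $t_0$ be such a time. If $n\ge2$, Lemmas~\ref{lem:bdry} and~\ref{lem:barrier} and compactness give $t_1>t_0$ with $\Xi>0$ on $[t_0,t_1]\times[0,\infty]$. If $n=1$, take any $t_1>t_0$. In both cases \eqref{eq:source} and $\kappa\le1$ show that the last term of \eqref{eq:psi} is nonpositive on $[t_0,t_1]$. For $C>\sup c$, the function $e^{-Ct}\psi$ then has no positive maximum on $[t_0,t_1]\times[0,\infty]$. So $\psi\le0$ up to time $t_1$, and hence for all times.

It follows that $(H+\kappa_0E)'=(\kappa_0-\kappa)E'\ge0$. Since $H(0)=\theta p_1$ and $E(0)=0$, this proves \eqref{eq:key}. Also $\kappa_0=\kappa(0)\le1$.\qed

\section{The RG flow}\label{sec:flow}

\subsection{The linearised flow}

A \emph{perturbation} of $F\in\cL$ is a function $\tilde F$ whose coefficients obey $|\tilde a_k|\le C(1+k)a_k$. We transport it by the derivative of the RG map. The coefficient bound persists under reblocking by the product rule. It persists under $e^{tD}$ because $e^{tD}z\partial_z=(z\partial_z+tD)e^{tD}$ and $a_{k+1}\le p_1a_k$. The last inequality also shows that $DF$ is a perturbation, and that
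\[
W=\tilde F/F,\qquad W_k=\partial_z^kW
\]
are $O(1+z)$ on $[0,\infty)$, locally uniformly in $t$. The variation of $p_k$ is $\tilde p_k=(-1)^{k-1}W_k(0)/(k-1)!$. Under reblocking, $W(z)$ becomes $mW(z/(m\ell))$.

\begin{lemma}\label{lem:mp}
The following hold under $e^{tD}$.

(i) Let $k\ge1$. While $(-1)^{i-1}W_i\ge0$ for all $1\le i<k$, the supremum of the negative part of $(-1)^{k-1}W_k$ grows at most by the factor $\exp(2k\int p_1\,dt)$.

(ii) If $\partial_tT_1=2p_1T_1$ and $\partial_tT_2=4p_1T_2+4p_2T_1$, then the pair of bounds $|W_1|\le T_1$, $|W_2|\le T_2$ is preserved.
\end{lemma}

\begin{proof}
Let $Z=zy$. Then $\partial_tW=z\partial_z^2W+(\theta+2Z)\partial_zW$, so
\[
\partial_tW_k=z\partial_z^2W_k+(\theta+k+2Z)\partial_zW_k+2\sum_{i=1}^k\binom kiZ^{(i)}W_{k+1-i}.
\]
The product formula gives $0\le(-1)^{i-1}Z^{(i)}\le i!\,p_i$ for $i\ge1$. The term $i=1$ is therefore a potential with values in $[0,2kp_1]$. In (i), the terms $i\ge2$ have sign $(-1)^{k-1}$. In (ii), the term $i=k=2$ is at most $4p_2T_1$ in absolute value.

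Both claims now follow from the maximum principle. It applies at $z=0$, where the diffusion vanishes and the drift points inward. It applies at infinity after subtracting an arbitrarily small multiple of $e^{Ct}(1+z)^2$.
\end{proof}

We will also use the bounds
\begin{equation}\label{eq:HE}
|\partial_z^kH|+|\partial_z^kE|\le C_kp_1p_k\qquad(k\ge1,\ z\ge0).
\end{equation}
They follow from $|y^{(i)}|\le i!\,p_{i+1}$, from $|zy^{(i)}|\le i!\,p_i$ for $i\ge1$, and from $p_ip_{k+1-i}\le p_1p_k$ and $p_{k+1}\le p_1p_k$.

\begin{lemma}\label{lem:CM}
For $\tilde F=-\partial_\nu F$, the function $W_1$ is completely monotone at every stage of the flow. In particular $\tilde p_k\ge0$ and $\tilde p_2^2\le2\tilde p_1\tilde p_3$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:mp}(i) and induction on $k$, it suffices to treat $F_0$. If $g=\infty$, then $W=zy$ and the claim is clear.

If $g<\infty$, then $-\partial_\nu F_0=DF_0$. So decreasing $\nu$ is an evolution under $e^{tD}$, and $W=H+E$. We have $W_1\ge0$ by \eqref{eq:mono}. As $\nu\to\infty$, \eqref{eq:ak} gives $a_k=(\nu+1)^{-\theta-k}(1+O(\nu^{-2}))$. Hence $p_1=\nu^{-1}+O(\nu^{-2})$ and $p_2=O(\nu^{-4})$. For $k\ge2$, \eqref{eq:HE} and $p_k\le p_2^{k/2}$ give $\sup|W_k|=O(\nu^{-2k-1})$. From a large value $\nu'$ down to a fixed $\nu$, the growth factor in Lemma~\ref{lem:mp}(i) is $O(\nu'^{2k})$. Letting $\nu'\to\infty$ proves $(-1)^{k-1}W_k\ge0$, by induction on $k$.

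The last inequality is the log-convexity of completely monotone functions.
\end{proof}

For this perturbation define
\[
X=\frac{p_1\tilde p_2}{p_2\tilde p_1},\qquad Y=\frac{p_1^2\tilde p_3}{p_2^2\tilde p_1}.
\]
Reblocking fixes $X$ and $Y$, and Lemma~\ref{lem:CM} gives $X\ge0$ and $X^2\le2Y$. Note that $\partial_\nu u=\tilde p_1/p_1^2$. From \eqref{eq:pk} and its linearisation, dropping the terms in $p_5$ and $\tilde p_4$, which have a favourable sign, we obtain
\begin{align}
\partial_\rho\log\partial_\nu u&=-\kappa_0(X-2),\label{eq:Q}\\
\partial_\rho X&=4-X+\lambda\big[2(2+\theta)RX-(1+\theta)X+(1+\theta)X^2-2(2+\theta)Y\big]\label{eq:X}\\
&\le4-X+2(2+\theta)\lambda RX,\notag\\
\partial_\rho Y&\le6R+6X-2Y+\lambda\big[4(2+\theta)R+(1+\theta)X\big]Y,\label{eq:Y}\\
\partial_\rho S&\le8R-2S+6(2+\theta)\lambda RS.\label{eq:S}
\end{align}
Initially $\tilde p_1>0$. For $g=\infty$ this is because $\tilde p_1=p_1$. For $g<\infty$, $\tilde p_1=p_1[(\theta+1)a_2/a_1-\theta a_1/a_0]$, which is positive by strict log-convexity of the integrals in \eqref{eq:ak}. By \eqref{eq:X}, $X$ cannot blow up in finite time. So \eqref{eq:Q} shows that $\partial_\nu u>0$ at every stage.

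\subsection{The critical point: proof of Theorem~\ref{thm:bulk}(a)}

The monotonicity statements have been proved above. Two lemmas remain.

\begin{lemma}\label{lem:zeroG}
If $u_j\le1$ for all $j$, then $\hat g_j\to0$.
\end{lemma}

\begin{proof}
For $d>4$ we have $\hat g_j\le L^{-(d-4)j}\hat g_0$. Let $d=4$, and suppose that $\hat g_j\downarrow g_*>0$. In every step, $p_1\ge1/\ell$ and $2g_*p_1^2\le\lambda\le1$. Since $p_k\le p_1^k$, \eqref{eq:pk} and the Arzel\`a--Ascoli theorem give a sequence of steps along which each $p_k(t)$ converges uniformly on $[0,\ell-1]$.

The limit solves \eqref{eq:pk}, satisfies \eqref{eq:key} for small $z\ge0$, and has $\hat g\equiv g_*$. By \eqref{eq:g}, $R\equiv2(1+\theta)/(2+\theta)<2$. The $z^2$ term of \eqref{eq:taylor} therefore vanishes, and so
\[
(3+\theta)S\le(1+\theta)(2R+1).
\]
Substitution in \eqref{eq:R} gives $\partial_\rho R\ge(3-R)(1-\kappa_0)$. But $\kappa_0\le1/m$ just after reblocking, so $\partial_\rho R>0$ at $t=0$. This contradicts the constancy of $R$.
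\end{proof}

\begin{lemma}\label{lem:trap}
For $K>1$ there is $\eta_K>0$ such that, if $\hat g_j<\eta_K$ and $u_j<1/K$, then $u_i<1/K$ for all $i\ge j$.
\end{lemma}

\begin{proof}
Suppose that $u_{j+1}\ge1/K$. As $u$ is nonincreasing in $t$, we have $\kappa_0\le2(1+\theta)K^2\eta_K$ throughout step $j+1$. For small $\eta_K$, \eqref{eq:rec} then gives $u_{j+1}<1/K$, a contradiction. Now iterate.
\end{proof}

The set of $\nu$ for which some $u_j$ exceeds $1$ is open and increasing, and it contains all large $\nu$. As $\nu\to-\infty$, we have $u_0\to0$ and $\hat g_0\le u_0^2/2\to0$. By Lemma~\ref{lem:trap}, the set is therefore $(\nu_c,\infty)$ with $\nu_c$ finite. On this set $u_j\to\infty$, by \eqref{eq:rec}.

At $\nu_c$, Lemma~\ref{lem:zeroG} gives $\hat g_j\to0$. Suppose that $u_j(\nu_c)<1/K$ for some $K>1$ and arbitrarily large $j$. Then the hypotheses of Lemma~\ref{lem:trap} hold at $\nu_c$ for some $j$, and by continuity they hold slightly above $\nu_c$. This is impossible, so $u_j(\nu_c)\to1$.\qed

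\subsection{The near-critical flow: proof of Theorem~\ref{thm:bulk}(b)}\label{sec:near}

\emph{Bounds.} Let $\eta<\eta_K$ be small, depending only on $K,n,L$. Choose $j_0$ and a compact interval $I$, with $\nu_c$ in its interior, such that $\hat g_{j_0}<\eta$ on $I$. The first $j_0$ steps are uniformly controlled on $I$ by compactness.

Let $\nu\in I\cap\I_N$. Lemma~\ref{lem:trap} and \eqref{eq:rec} give $1/K\le u_j\le K$ for $j_0\le j\le N$. So in steps $j_0+1,\dots,N$ we have $u\asymp1$ and $\lambda\le2K^2\eta$, and each step has $\rho$-length $\int_jp_1\,dt\asymp1$. Since $p_3\le p_2^{3/2}$, we have $\lambda R\le\sqrt\lambda$. For small $\eta$, \eqref{eq:R}, \eqref{eq:X} and \eqref{eq:S} thus give
\[
\partial_\rho R\le3-R/2,\qquad\partial_\rho X\le4-X/2,\qquad\partial_\rho S\le8R-S.
\]
After a bounded number of steps, $R\le7$ and $X\le9$, and then \eqref{eq:Y} gives $\partial_\rho Y\le96-Y$. Thus $R,S,X,Y$ are uniformly bounded, and
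\begin{equation}\label{eq:RX}
\partial_\rho R=3-R+O(\hat g),\qquad\partial_\rho X=4-X+O(\hat g).
\end{equation}

\emph{The interval $\I_N$.} Reblocking multiplies $\partial_\nu u$ by $\ell$. With \eqref{eq:Q}, $X\le9$ and $\eta$ small, this gives $\partial_\nu u_N\ge c\,\ell^{N/2}$ on $I\cap\I_N$. So $I\cap\I_N$ has length $O(\ell^{-N/2})$. For large $N$ the interval $\I_N$ contains $\nu_c$, so it lies inside $I$ and shrinks to $\nu_c$.

\emph{The coupling constant.} By monotonicity of $\hat g$ and continuity in $\nu$ at each fixed scale, $\hat g_j\to0$ as $j\to\infty$, uniformly in $N\ge j$ and $\nu\in\I_N$. In step $j$, \eqref{eq:RX} gives
\begin{equation}\label{eq:RX2}
|R-3|+|X-4|=O\big(e^{-cj}+\hat g_{\lfloor j/2\rfloor}\big).
\end{equation}
Solving \eqref{eq:rec} backwards gives $u_j-1=\ell^{j-N}(u_N-1)+O(\hat g_j)$. Also, \eqref{eq:g} reads
\begin{equation}\label{eq:g2}
\partial_\rho\log\hat g=-\lambda\big(n+8+O(|R-3|)\big).
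\end{equation}

Let $d=4$. Since $\lambda=2\hat gp_1^2$ and $\partial_tp_1=(1-\kappa_0)p_1^2$, we get $\partial_t\hat g^{-1}=(n+8+o(1))\,\partial_t(p_1^2)$. Hence
\[
\hat g_j^{-1}-\hat g_{j-1}^{-1}=(n+8+o(1))\big(u_j^{-2}-\ell^{-2}u_{j-1}^{-2}\big).
\]
These increments are bounded, and they tend to $B$ when $j\to\infty$ and $N-j\to\infty$. So $\hat g_j\sim(Bj)^{-1}$ uniformly.

Let $d>4$. The quantity $\log(L^{(d-4)j}\hat g_j)$ has increments $O(L^{-(d-4)j})$. At $\nu_c$ it therefore converges to a finite limit, which we call $\log g_\infty$. The same bound on the increments, with continuity at each fixed scale, gives $\hat g_N\sim b_N$ uniformly on $\I_N$.

This proves \eqref{eq:bulk1} and the first part of \eqref{eq:bulk2}.

\emph{The derivative.} In step $j$ let
\[
\Pi=\ell^{-j}\big(L^{(d-4)j}\hat g\big)^{-\hat\gamma}\,\partial_\nu u.
\]
Reblocking does not change $\Pi$. We have $2\kappa_0=(n+2)\lambda=\hat\gamma(n+8)\lambda$, so the leading terms in \eqref{eq:Q} and \eqref{eq:g2} cancel. By \eqref{eq:RX2}, $\partial_\rho\log\Pi=O(j^{-2})$. This is summable, so $\Pi_N$ converges uniformly on $\I_N$ to a constant $\Pi_\infty\in(0,\infty)$. Thus
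\[
\partial_\nu u_N\sim\Pi_\infty\ell^N\big(L^{(d-4)N}b_N\big)^{\hat\gamma}.
\]
We define $A_d$ so that the right-hand side equals $v_N^{-1}$.\qed

\section{RG flow with observables: proof of Theorem~\ref{thm:obs}}\label{sec:obs}

\subsection{An exact formula}

By symmetry, the two-point function at $(x',y')$ depends only on $j_{x'y'}$. Let $j=j_{ox}\ge1$. Add $\mu c$ to the coupling of every ordered pair $(x',y')$ with $j_{x'y'}=j$, where $c=\frac m{m-1}(m\ell)^{-j}$, and differentiate at $\mu=0$.

At the start of step $j$, the function $F$ is a product of $m$ equal factors. The terms of $DF$ in which two different factors are differentiated correspond to couplings between different sub-blocks. They sum to $(1-1/m)EF$. So our change of couplings gives the perturbation $W=E$ at the start of step $j$. Its coefficients lie between $0$ and those of $2DF$, so it satisfies the required bound.

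At any time of a step $i\ge j$, let $G$ be the two-point function of the block $\Lambda_i$, and set
\[
\Sigma=c\sum_{x',y'\in\Lambda_i:\,j_{x'y'}=j}G(x',y')=m^i\ell^{-j}G(o,x).
\]
Then $\Sigma$ vanishes at the start of step $j$, and each later reblocking multiplies it by $m$. We claim that $\partial_t\Sigma=\tilde p_1$.

For $n\ge1$, this holds because $\theta\Sigma$ and $\theta p_1$ are the $\mu$- and $t$-derivatives of the logarithm of the partition function. For $n=0$, cut a walk at a marked step. Both sides then equal $c(m\ell)^{-i}$ times the weight of pairs of walks such that the endpoint $x'$ of one and the starting point $y'$ of the other satisfy $j_{x'y'}=j$. The same identity holds during the final evolution. Therefore
\begin{equation}\label{eq:exact}
G^*_{\nu,N}(x)=\ell^j\sum_{i=j}^Nm^{-i}\int_i\tilde p_1\,dt+\ell^jm^{-N}\int_0^\tau\tilde p_1\,dt,
\end{equation}
where the last integral is over the final evolution.

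For $x=o$, perturb the diagonal couplings instead. Then $W=H+E$ at $F_0$, and \eqref{eq:exact} holds with $j=0$ and with the term $i=0$ replaced by $1/u_0$.

\subsection{Estimates}

Let $j\ge1$. At the start of step $j$ we have $\tilde p_1=p_1^2$. By \eqref{eq:HE}, we may apply Lemma~\ref{lem:mp}(ii) with initial values $T_1=Cp_1^2$ and $T_2=Cp_1p_2$. At each reblocking we rescale $T_k$ in the same way as $p_k$. With $U=p_1T_2/(p_2T_1)$,
\[
\partial_\rho\log(T_1/p_1^2)=2\kappa_0,\qquad\partial_\rho U\le4-U+2(2+\theta)\lambda RU.
\]
By \eqref{eq:bulk1}, $U$ stays bounded. Since $|\tilde p_k|\le T_k$ for $k=1,2$,
\[
\partial_\rho\frac{\tilde p_1}{p_1^2}=\frac{2\kappa_0\tilde p_1-(1+\theta)\tilde p_2/p_1}{p_1^2}=O\Big(\frac{\lambda T_1}{p_1^2}\Big).
\]
Reblocking multiplies both $\tilde p_1/p_1^2$ and $T_1/p_1^2$ by $\ell$. Let $e_{ji}=\exp(C\sum_{k=j}^ib_k)-1$. Integration gives, in step $i\le N$,
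\begin{equation}\label{eq:lin}
\ell^{j-i}\tilde p_1=p_1^2\big(1+O(e_{ji})\big),\qquad\ell^{j-i}T_2=O\big(b_i(1+e_{ji})\big).
\end{equation}
Since $\partial_tp_1=(1-\kappa_0)p_1^2$, the $i$th term of \eqref{eq:exact} equals
\begin{equation}\label{eq:term}
m^{-i}(c_i-c_{i-1})+O\big((\ell/m)^ie_{ji}\big).
\end{equation}

For the final evolution, take $F=F_N/F_N(0)$ and subtract a constant from $W$ so that $W(0)=0$. This does not affect $\tilde p_1$. We have
\[
\int_0^\tau\tilde p_1\,dt=\frac1{a_0(\tau)}\,\E\Big[\frac{(WF)(\tau\Gamma_{\theta+1})}{\Gamma_{\theta+1}}\Big].
\]
For $\theta>0$ this follows from \eqref{eq:heat} and $\partial_tW(0)=\theta\tilde p_1$. For $\theta=0$ it follows by integrating $\tilde p_1(t)=\E\,(\partial_z(WF))(t\Gamma_1)$.

At scale $N$, $|W(z)-\tilde p_1z|\le T_2z^2/2$. Lemma~\ref{lem:zero} applies with $\eps\asymp b_N^{1/2}$, and gives
\[
\frac{\E F(\tau\Gamma_{\theta+1})}{a_0(\tau)}\sim\frac{u_N}{u_\fin},\qquad\frac{\E F(\tau\Gamma_{\theta+2})}{\E F(\tau\Gamma_{\theta+1})}=O(b_N^{-1/2}).
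\]
With \eqref{eq:lin}, the last term of \eqref{eq:exact} therefore equals
\begin{equation}\label{eq:last}
\frac\tau{u_N}\,\frac{\chi_N^*}{m^N}\big(1+o(1)+O(e_{jN})\big).
\end{equation}
The same lemma shows that $\chi_N^*m^{-N}=O(h_N^2)$.

\subsection{Conclusion}

Suppose that $j\to\infty$. We have $e_{ji}=O((i/j)^C)$, and $e_{ji}\to0$ if $i/j\to1$. So the errors in \eqref{eq:term} sum to $o((\ell/m)^j)$, whereas the main terms sum to a quantity of order $(\ell/m)^j$. In \eqref{eq:last}, $e_{jN}\to0$ if $d>4$ or if $j/N\to1$. In the remaining case we may assume that $d=4$ and $N-j\ge cN$, and then $e_{jN}h_N^2=o((\ell/m)^j)$. This proves \eqref{eq:obs}.

Now fix $x$. The $i$th term of \eqref{eq:exact} is $O(i^C(\ell/m)^i)$, and the last term is $O(N^Ch_N^2)=o(1)$. These upper bounds also hold for $x=o$, by \eqref{eq:HE} and the same argument. Each term is continuous in $\nu$, and $\nu_N\to\nu_c$. By dominated convergence,
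\[
G^*_{\nu,N}(x)\to G_c(x):=\ell^j\sum_{i\ge j}m^{-i}\int_i\tilde p_1\,dt\,\Big|_{\nu=\nu_c}.
\]
From \eqref{eq:term} and $u_i(\nu_c)\to1$ we get $G_c(x)\sim\C_{0,\infty}(x)$ as $|x|\to\infty$.

It remains to show that $G_c>0$. For $n=0$, keep only the shortest walk in \eqref{eq:walk}. For $n\ge1$ and $x\ne o$, the initial perturbation $E=M^2/2$ is increasing in $z$. So $\tilde p_1\ge0$ at all stages by Lemma~\ref{lem:mp}(i), and $\tilde p_1>0$ initially. Finally, $G_c(o)\ge G_c(x)$ by Cauchy--Schwarz.\qed

\appendix
\section{Entire functions: proofs of Lemmas~\ref{lem:LY} and~\ref{lem:zero}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:zero}]
With $\gamma=\max_i\gamma_i\le p_3^{1/3}$, the product formula gives, for $z\ge0$,
\[
-\tfrac12p_2z^2\le\log F-p_1z\le-\frac{p_2z^2}{2(1+\gamma z)}.
\]
Put $z=\tau\zeta/\eps$. Since $\gamma/\sqrt{p_2}\le(R\sqrt\lambda)^{1/3}\to0$,
\[
e^{-\sigma\zeta-\zeta^2}\le e^{-\zeta/\eps}F(\tau\zeta/\eps)\le\exp\Big[-\sigma\zeta-\frac{\zeta^2}{1+o(1)\zeta}\Big].
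\]
The first claim is trivial for $\alpha=0$. For $\alpha>0$ it follows by dominated convergence along subsequences on which $\sigma$ converges. If $\sigma\to\infty$, first replace $\zeta$ by $\zeta/\sigma$.

Next, $F^{(k)}/F$ is $k!$ times the $k$th elementary symmetric function of the numbers $\gamma_i/(1+\gamma_iz)$. Their sum $y$ lies in $[p_1-p_2z,p_1]$, and their squares sum to at most $p_2$. Hence
\[
1-C_k\lambda(1+p_1z)\le\frac{F^{(k)}(z)}{p_1^kF(z)}\le1.
\]
Insert this in \eqref{eq:heat}. The ratio $\cK_{\alpha+1}/\cK_\alpha$ is bounded when $\sigma$ is bounded below. By the first claim, the relative error is therefore $O(\lambda/\eps)=O(\sqrt\lambda)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:LY}]
The inclusion $\cC\subset\cL$ is the Lee--Yang property, known for spins from \cite{Koz,KW}. We give a proof that includes $\theta=0$.

We have $\Omega\in\cL$, because the Bessel functions of order greater than $-1$ have only real zeros. By Laguerre's theorem, a locally uniform limit of elements of $\cL$ that is positive at $0$ has the form $F(0)e^{bz}\prod_i(1+\gamma_iz)$. If the limit lies in $\cE$, then $b=0$. Also, partial products converge in $\cE$. So it suffices to show that $e^{tD}$ preserves polynomials in $\cL$.

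With $z=h^2/2$ we have $D=\frac12\partial_h^2+(\theta-\frac12)\partial_z$. The operators $1\pm c\,\partial_x$, with $c$ real, preserve real-rooted polynomials. Taking $h=ix$, it follows that $e^{s\partial_h^2/2}$ preserves polynomials in $z$ with only nonpositive real zeros. The operator $e^{s(\theta-1/2)\partial_z}$ is a translation, so it preserves real-rootedness. On polynomials of a fixed degree, the Trotter approximations converge to $e^{sD}F$ uniformly for $s\in[0,t]$, and $e^{sD}F$ has strictly positive coefficients. So for a fine enough partition, all the approximations have positive coefficients, and by induction their zeros are negative. The limit $e^{tD}F$ is then in $\cL$.

It remains to show that $F_0\in\cC$ when $g<\infty$. We use the Curie--Weiss approximation of Simon and Griffiths \cite{SG}. The function $\Omega(z/k)^k$ has $p_1=1$, $p_2\asymp1/k$, and $R$ independent of $k$. Let $\eps_k=\sqrt{p_2/2}$. For $\sigma\in\R$ and large $k$, define
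\[
\Psi_{k,\sigma}(z)=\eps_k^\theta\,\Big(e^{(1-\sigma\eps_k)D}\,\Omega(\cdot/k)^k\Big)(\eps_kz)\in\cC_0.
\]
By Lemma~\ref{lem:zero}, its $i$th coefficient tends to $\cK_{\theta+i}(\sigma)$ as $k\to\infty$. This is \eqref{eq:ak} with $g=1$ and $\nu+1=\sigma$. Since $e^{tD}\Psi_{k,\sigma}=\Psi_{k,\sigma-t}$, the coefficient $a_1(t)$ in \eqref{eq:heat} is bounded in $k$ for each $t$. So the sequence is bounded in $\cE$, and hence converges there. General $g$ follows by rescaling $z$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABBD} O.~Abdelghani, R.~Bauerschmidt, T.~Bodineau and B.~Dagallier. The Ding--Song--Sun inequality for a class of even ferromagnets. arXiv:2609.08980.
\bibitem{AD} M.~Aizenman and H.~Duminil-Copin. Marginal triviality of the scaling limits of critical 4D Ising and $\phi_4^4$ models. \emph{Ann. Math.} 194 (2021), 163--235.
\bibitem{BBS} R.~Bauerschmidt, D.C.~Brydges and G.~Slade. \emph{Introduction to a Renormalisation Group Method}. Lecture Notes in Mathematics 2242, Springer, 2019.
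\bibitem{BI} D.C.~Brydges and J.Z.~Imbrie. Green's function for a hierarchical self-avoiding walk in four dimensions. \emph{Commun. Math. Phys.} 239 (2003), 549--584.
\bibitem{HHW} T.~Hara, T.~Hattori and H.~Watanabe. Triviality of hierarchical Ising model in four dimensions. \emph{Commun. Math. Phys.} 220 (2001), 13--40.
\bibitem{Koz} Yu.V.~Kozitsky. Hierarchical ferromagnetic vector spin model possessing the Lee--Yang property. Thermodynamic limit at the critical point and above. \emph{J. Stat. Phys.} 87 (1997), 799--820.
\bibitem{KW} Yu.~Kozitsky and L.~Wo{\l}owski. A nonlinear dynamical system on the set of Laguerre entire functions. arXiv:math/9909182.
\bibitem{LY} P.~Li and S.-T.~Yau. On the parabolic kernel of the Schr\"odinger operator. \emph{Acta Math.} 156 (1986), 153--201.
\bibitem{LPS} Y.~Liu, R.~Panis and G.~Slade. A torus plateau for the high-dimensional Ising model. \emph{Commun. Math. Phys.} 406 (2025).
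\bibitem{MPS} E.~Michta, J.~Park and G.~Slade. Boundary conditions and universal finite-size scaling for the hierarchical $|\varphi|^4$ model in dimensions 4 and higher. arXiv:2306.00896.
\bibitem{New} C.M.~Newman. Inequalities for Ising models and field theories which obey the Lee--Yang theorem. \emph{Commun. Math. Phys.} 41 (1975), 1--9.
\bibitem{Park} J.~Park. Torus scaling limits and the plateau of the critical weakly coupled $|\varphi|^4$ model in $d\ge4$. arXiv:2511.06321.
\bibitem{PS} J.~Park and G.~Slade. Boundary conditions and the two-point function plateau for the hierarchical $|\varphi|^4$ model in dimensions 4 and higher. arXiv:2405.17344.
\bibitem{SG} B.~Simon and R.B.~Griffiths. The $(\phi^4)_2$ field theory as a classical Ising model. \emph{Commun. Math. Phys.} 33 (1973), 145--164.
\bibitem{Wat} H.~Watanabe. Triviality of hierarchical $O(N)$ spin model in four dimensions with large $N$. arXiv:hep-lat/0311005.
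\end{thebibliography}

\end{document}
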